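\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\bdry}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\s}{\vskip.1in}
\newcommand{\n}{\noindent}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}

\begin{document}

\title[Pseudo-Anosov flows from taut foliations]{Construction of pseudo-Anosov flows from taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every closed oriented hyperbolic $3$-manifold with a cooriented taut foliation admits a pseudo-Anosov flow. Nothing is assumed about the branching, the depth, or the smoothness of the foliation.
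\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to construct a pseudo-Anosov flow from an arbitrary cooriented taut foliation of a hyperbolic $3$-manifold. The precise statement is as follows:

\begin{thm}\label{main thm}
Let $M$ be a closed oriented hyperbolic $3$-manifold and let $\F$ be a cooriented taut $C^0$ foliation of $M$.
\be
\item $M$ admits a pseudo-Anosov flow $\vp$.
\item $\vp$ can be chosen so that each of its closed orbits has a positive multiple which is freely homotopic to a loop positively transverse to $\F$.
\ee
\end{thm}

Pseudo-Anosov flows are understood in the topological sense and include Anosov flows. By Inaba-Matsumoto \cite{IM} and Paternain \cite{Pa}, every expansive flow without fixed points on a closed $3$-manifold is pseudo-Anosov, and this is the criterion we use.

Our starting point is the work of Bao-Honda \cite{BH}, who define cylindrical contact homology for Reeb flows without contractible orbits by trading the elliptic orbits below a given action for hyperbolic ones. Their perturbations need not converge smoothly as the action grows. The one example that they can compute directly, the geodesic flow of a hyperbolic surface, is uniformly hyperbolic from the start. This raises the question of which manifolds in the range of their theory carry a uniformly hyperbolic flow, with pronged orbits allowed. The main general source of Reeb flows without contractible orbits on hyperbolic manifolds is taut foliations, by Zung \cite{Zu}. Theorem~\ref{main thm} answers the question for all these manifolds.

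In foliation theory the problem is older. A conjecture which goes back to Thurston \cite{Th} and Gabai-Mosher \cite{Mo} says that $\F$ is almost transverse to a pseudo-Anosov flow; see \cite{BR} for a recent mention. Such flows have been constructed for finite depth foliations (Gabai-Mosher \cite{Mo}), for $\R$-covered foliations (Calegari \cite{Ca1} and Fenley \cite{Fe}, following \cite{Th}), and for foliations with one-sided branching (Calegari \cite{Ca3}). For a general foliation the closest result is that of Calegari \cite{Ca4}: either $\F$ is an Anosov foliation, or it is transverse to two very full genuine laminations. It remained open whether $M$ has any pseudo-Anosov flow. In a parallel direction, Frankel-Landry \cite{FL} obtain pseudo-Anosov flows from quasigeodesic flows.

\begin{rmk}
Theorem~\ref{main thm} settles the existence part of the conjecture. We do not prove that $\vp$ is almost transverse to $\F$; part (2) is a homotopical version of that property. We also do not claim that $\vp$ is a Reeb flow.
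\end{rmk}

\begin{proof}[Outline of proof.]
The known constructions for $\R$-covered foliations and one-sided branching intersect two laminations. We use only one, and find the flow lines from the geometry of its leaves.

In Sections~\ref{section: descending} and \ref{section: lamination} we construct a minimal lamination $\Lambda$ transverse to $\F$, such that the foliation induced on each lifted leaf of $\Lambda$ does not branch in the positive direction. This is a variant of the lamination of \cite{Ca4}, built from a variant of the leftmost sections of Thurston and Calegari-Dunfield \cite{CD}.

In Section~\ref{section: funnel} we show that the absence of positive branching selects an ideal point of each leaf of $\Lambda$, which varies continuously. Following Chanda-Fenley \cite{CF}, we call it a {\em funnel}. The proof applies the periodic markers of \cite{CD} to $\Lambda$ instead of $\F$; see Fenley-Potrie \cite{FP} for a related study of the intersection of two foliations. Flowing toward the funnel contracts the leaves and expands a transverse measure.

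If $\Lambda\not=M$, its complementary regions are solid tori, and each of their sides contains one closed orbit. These orbits could a priori run in opposite directions, as they do for the incoherent attractors of Christy \cite{Ch}. We exclude this in Section~\ref{section: complement}. The argument uses the semigroup property of our sections, which is the reason for not starting from an arbitrary universal circle. In Section~\ref{section: gluing} we close up the complementary regions, in the spirit of \cite{Mo}, and verify expansivity.
\end{proof}

\section{Taut foliations and markers}

\begin{convention}
We write $G=\pi_1(M)$, and a tilde denotes the lift to the universal cover. If $\F$ is $\R$-covered, then it is transverse to a pseudo-Anosov flow by \cite{Ca1,Fe}, and Theorem~\ref{main thm} holds. {\em From now on $\F$ is not $\R$-covered.} We are free to reverse its coorientation, since we can reverse $\vp$.
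\end{convention}

We will use the following results.

\begin{thm}\label{thm: cited}
Let $\Lambda$ be an essential lamination of $M$ in the sense of \cite{GO}, for example $\F$.
\be
\item (Calegari \cite{Ca2}) $\Lambda$ is isotopic to a lamination with smooth leaves which vary continuously in the $C^\infty$ topology.
\item (Candel \cite{Can}) It then has a leafwise metric of curvature $-1$ which is continuous, together with its leafwise derivatives.
\item (Gabai \cite{Ga}, Li \cite{Li}) Some leaf of $\Lambda$ is not simply connected.
\ee
\end{thm}

We apply (1) and (2) to $\F$, and extend the leafwise metric to a metric on $M$.

\subsection{The leaf space}

By Novikov's theorem, the leaves of $\wt\F$ are properly embedded planes, and each meets a lifted foliation chart in at most one plaque. Their leaf space $L$ is a simply connected, oriented, non-Hausdorff $1$-manifold. We refer to the leaves of $\wt\F$ as {\em levels} and write $\ell:\wt M\to L$ for the projection. We write $\nu<\lambda$ if a positive transversal runs from $\nu$ to $\lambda$; its image is the interval $[\nu,\lambda]$. Two distinct levels $\lambda,\mu$ form a {\em branching pair} if $\{\kappa<\lambda\}=\{\kappa<\mu\}$. After reversing the coorientation if necessary, a branching pair exists.

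We recall two elementary properties of $L$.
\be
\item[(L1)] Each level separates $L$ into a positive and a negative side. A connected set which contains $\nu\leq\lambda$ contains $[\nu,\lambda]$. The intersection of two connected open sets is connected.
\item[(L2)] If incomparable levels $\lambda,\mu$ have a common lower bound, then there is a branching pair $\lambda'\leq\lambda$, $\mu'\leq \mu$ such that the common lower bounds are exactly the levels $\kappa<\lambda'$.
\ee

\begin{defn}
A nonempty connected open set $V\subset L$ is {\em directed} if any two levels of $V$ with a common lower bound in $V$ are comparable.
\end{defn}

The set $\{\kappa<\lambda\}$ is directed, and so is every nonempty connected open subset of a directed set. If $V$ is directed and $\kappa\in V$, then $\{\mu\in V\mid \mu\geq\kappa\}$ is a half-open interval. Hence having a common upper bound in $V$ is an equivalence relation with open classes, and {\em any two levels of $V$ have a common upper bound in $V$}. By (L1), the levels of $V$ on the negative side of $\kappa$ are exactly those which are $<\kappa$.

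\subsection{Markers}

Let $E\to L$ be the oriented circle bundle whose fiber $E_\lambda$ is the circle at infinity of $\lambda$. Along a transversal it is identified with the unit tangent bundle of $\wt\F$. Inequalities between points or sections of $E$ refer to lifts to the fiberwise universal cover $\wh E$, whose deck transformation is written $x\mapsto x+1$.

Fix $\varepsilon>0$ such that every ball of radius $10\varepsilon$ lies in a chart of a fixed finite atlas for $\F$. In particular, incomparable levels are at least $10\varepsilon$ apart. Consider a continuous family of leafwise geodesic rays $r_\kappa\subset\kappa$, where $\kappa$ ranges over a nondegenerate closed interval, such that $\kappa\mapsto r_\kappa(t)$ has diameter less than $\varepsilon$ for every $t$. The endpoints of the rays form a continuous section of $E$, called a {\em marker}. A marker is {\em on the positive (resp.\ negative) side of $\lambda$} if its domain contains $\lambda$ and a level above (resp.\ below) $\lambda$.

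\begin{lemma}\label{lemma: markers}
$\mbox{}$
\be
\item Two markers which agree at one level agree at all their common levels.
\item The values of the markers on a given side of $\lambda$ are dense in $E_\lambda$.
\ee
\end{lemma}

\begin{proof}
(1) At any common level the two rays are eventually $3\varepsilon$-close in $\wt M$. They then lie in common plaques, so they have the same endpoint.

(2) Without reference to a side, this is the Leaf Pocket Theorem of Thurston and Calegari-Dunfield \cite[Section 5]{CD}. We explain how to prescribe the side. Each minimal set of $\F$ meets an open set whose points see, on each side of their level, two markers at a visual angle bounded away from zero. For a compact leaf, use two closed geodesics. On either side, the holonomy around each of them, suitably oriented, maps arbitrarily short transversals into themselves, and this gives a marker as in \cite[Section 5]{CD}. For any other minimal set, take a leaf which the set approaches from both sides. Two of its markers with distinct values are on the same side, and we use the levels interior to both domains.

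By compactness, every point is within a bounded leafwise distance of one of finitely many such open sets. Hence every $x\in\lambda$ sees two markers on the given side at a definite visual angle. As $x$ tends to $\xi\in E_\lambda$, the value of at least one of them approaches $\xi$.
\end{proof}

\section{Descending sections}\label{section: descending}

\subsection{The sections $s_x$}

\begin{prop}\label{prop: sections}
There are continuous sections $s_x$ over $\{\kappa\leq\lambda\}$, one for each $\lambda\in L$ and $x\in\wh E_\lambda$, such that $s_x(\lambda)=x$ and the following hold:
\be
\item $s_x$ is nondecreasing in $x$, $s_{x+1}=s_x+1$, and the induced sections of $E$ depend $G$-equivariantly on $x$.
\item If $y=s_x(\kappa)$, then $s_x=s_y$ below $\kappa$.
\item If $m$ is a marker and $\kappa'\leq\kappa\leq\lambda$, with $\kappa',\kappa$ in the domain of $m$, then each of the inequalities $s_x\leq m$ and $s_x\geq m$ passes from $\kappa$ to $\kappa'$.
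\item Over any closed interval, the sections have a common modulus of continuity.
\ee
\end{prop}

\begin{proof}
Fix $\nu<\lambda$. Call a function $\sigma$ on $[\nu,\lambda]$, with $\sigma(\kappa)\in\wh E_\kappa\cup\{\pm\infty\}$, {\em admissible} if $\sigma(\lambda)=x$ and, for every marker $m$, the inequality $\sigma\leq m$ passes from higher to lower levels. We do not require continuity. The function which is $-\infty$ below $\lambda$ is admissible, and so is any supremum of admissible functions. Let $s_x$ be the largest one. It does not depend on $\nu$, since admissible functions can be restricted, and can be extended by $-\infty$.

Half of (3) holds by definition. Suppose $s_x(\kappa)\geq m(\kappa)$. Let $\sigma=\max(s_x,m)$ on $[\kappa',\kappa]$ and $\sigma=s_x$ elsewhere. We check that $\sigma$ is admissible. Let $n$ be a marker over $[\kappa_2,\kappa_1]$ with $\sigma(\kappa_1)\leq n(\kappa_1)$. Then $s_x\leq n$ on $[\kappa_2,\kappa_1]$. If $\kappa_2\in[\kappa',\kappa]$, then $m\leq n$ at the level $\min(\kappa,\kappa_1)$, and hence at $\kappa_2$ by Lemma~\ref{lemma: markers}(1). Thus $\sigma$ is admissible, so $\sigma=s_x$. This proves (3).

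Since there are markers on both sides of each level, (3) shows that the set of $\kappa$ for which $s_x$ is finite on $[\kappa,\lambda]$ is open and closed. Hence $s_x$ is finite. Given a level $\kappa$ and $\eta>0$, choose finitely many markers on each side of $\kappa$ with $\eta$-dense values. By (3), every $s_x$ is confined near $\kappa$ between two of them which are $O(\eta)$ apart. This gives continuity and (4).

Property (2) holds because restrictions and concatenations of admissible functions are admissible. By (2), sections which meet stay together, so they do not cross. The rest of (1) is clear from the definition.
\end{proof}

We write $s_x^0=s_x$ and $s_x^\pm=\lim_{x'\to x^\pm}s_{x'}$. These sections are continuous by (4), and $s_x^\epsilon$ is nondecreasing with respect to the lexicographic order on $\wh E_\lambda\times\{-,0,+\}$.

\begin{defn}
A section $\sigma$ over a directed set $V$ is {\em descending} if, for each $\lambda\in V$, it agrees below $\lambda$ with one of $s^-_{\sigma(\lambda)}$, $s^0_{\sigma(\lambda)}$, $s^+_{\sigma(\lambda)}$.
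\end{defn}

If $x_n\to x$, then every limit of the $s_{x_n}^{\epsilon_n}$ is one of the three sections $s_x^\epsilon$. Hence locally uniform limits of descending sections are descending. In particular $s_x^\pm$ are descending, by Proposition~\ref{prop: sections}(2).

\subsection{Behavior at a branching pair}

\begin{lemma}\label{lemma: branching}
Let $\lambda,\mu$ be a branching pair.
\be
\item The sections $s_x^\epsilon$, $x\in\wh E_\lambda$, can be divided into blocks $A_j=A_0+j$, and the sections $s_y^\epsilon$, $y\in\wh E_\mu$, into blocks $B_j=B_0+j$, so that $A_j\leq B_j\leq A_{j+1}$ on $\{\kappa<\lambda\}$.
\item As $\kappa$ increases to $\mu$, all the $s_x^\epsilon(\kappa)$, $x\in E_\lambda$, converge to the same point of $E_\mu$.
\item For $\kappa<\lambda$ close to $\lambda$, the map $\wh E_\lambda\to\wh E_\kappa$, $x\mapsto s_x(\kappa)$, has a jump of less than one full turn.
\ee
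\end{lemma}

\begin{proof}
Take two markers on the negative side of $\lambda$. For $\kappa<\lambda$ close to $\lambda$, their values in $E_\kappa$ are joined by a path in $\kappa$ which stays within $2\varepsilon$ of $\lambda$: use the two rays and a connecting arc pushed off $\lambda$. The same holds for $\mu$. The two paths stay apart, so their pairs of endpoints are disjoint and unlinked. By Lemma~\ref{lemma: markers}(1), the lifted markers on the negative sides of $\lambda$ and $\mu$ are totally ordered as germs at the top of $\{\kappa<\lambda\}$. They therefore form alternating blocks
$$\dots<\mathcal A_0<\mathcal B_0<\mathcal A_1<\mathcal B_1<\cdots,$$
where $\mathcal A_j=\mathcal A_0+j$ belongs to $\lambda$ and $\mathcal B_j=\mathcal B_0+j$ belongs to $\mu$.

Given $x\in\wh E_\lambda$, let $j$ be the least index such that some $n\in\mathcal A_j$ has $n(\lambda)\geq x$, and put $s_x$ in $A_j$. Then $s_x\leq n$. We claim that $s_x\geq m$ for every $m\in\mathcal B_{j-1}$. Replace $s_x$ by $\max(s_x,m)$ wherever both are defined. The result is admissible: the constraints which start below $\lambda$ are checked as before, and a marker whose value at $\lambda$ is at least $x$ lies in some $\mathcal A_i$ with $i\geq j$, so it exceeds $m$. The claim follows by maximality.

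In the same way each $s_y$ is put in a block $B_j$; it is at least every member of $\mathcal A_j$ and at most some member of $\mathcal B_j$. This gives the inequalities of (1) near the top, and Proposition~\ref{prop: sections}(2) carries them to all lower levels. We put $s_x^\pm$ in the block of the sections which converge to it, and likewise for $s_y^\pm$. This proves (1).

The sections in $A_j$ lie between $\mathcal B_{j-1}$ and $\mathcal B_j$, so (2) follows from the density of markers in $E_\mu$. The map in (3) misses the interval between two members of $\mathcal B_0$, so it has a jump. Its image contains two distinct points of $E_\kappa$, so the jump is less than a full turn.
\end{proof}

\section{The lamination $\Lambda$}\label{section: lamination}

\subsection{Walls}

\begin{defn}
A {\em wall} $P$ consists of a directed set $V_P$ and two descending sections of $E$ over $V_P$, called its {\em ends}. We require that the ends be distinct at each level $\kappa\in V_P$, and that the union of the geodesics $P_\kappa\subset\kappa$ which join them be closed in $\wt M$.

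Walls $P,Q$ are {\em unlinked} if their ends $\sigma_1,\sigma_2$ and $\tau_1,\tau_2$ can be labeled and lifted so that
$$\sigma_1\leq\sigma_2\leq\tau_1\leq\tau_2\leq\sigma_1+1\quad\mbox{on all of } V_P\cap V_Q.$$
\end{defn}

We identify $P$ with the union of the $P_\kappa$. It is a surface which fibers over the simply connected space $V_P$ with fiber $\R$, so it is a properly embedded plane. We will often use the following observation:
\be
\item[(W)] Finitely many walls which agree on the nonempty intersection of their domains are equal.
\ee
Indeed, since walls are closed, that intersection is closed in each domain.

For $x\in E_\lambda$, take one of the pairs $(s_x^-,s_x)$, $(s_x,s_x^+)$, and restrict it to a component $V$ of the set of $\kappa<\lambda$ where its members differ in $E_\kappa$. We call the result a {\em wedge based at $\lambda$}. Wedges exist by Lemma~\ref{lemma: branching}(3).

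\begin{lemma}\label{lemma: wedges}
Wedges are walls, and any two of them are unlinked.
\end{lemma}

\begin{proof}
Let $\kappa\in\overline V-V$. It suffices to show that the two ends have the same limit in $E_\kappa$. This is clear if $\kappa\leq\lambda$. Otherwise, by (L2), $\kappa$ forms a branching pair with some $\lambda'\leq\lambda$, and we apply Lemma~\ref{lemma: branching}(2).

Now let $P$ and $Q$ be based at $\lambda$ and $\mu$. If $\lambda\leq\mu$, then below $\lambda$ all four ends have the form $s_x^\epsilon$ with $x\in\wh E_\lambda$. Those of $P$ are consecutive in the lexicographic order, so $P$ and $Q$ are unlinked. If $\lambda$ and $\mu$ are incomparable and the domains meet, let $\lambda',\mu'$ be as in (L2). In the notation of Lemma~\ref{lemma: branching}(1) for $\lambda',\mu'$, we lift the ends of $P$ to $A_0$ and those of $Q$ to $B_0$.
\end{proof}

\subsection{Compactness}

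A {\em pointed wall} is a pair $(P,x)$ with $x\in P$. We say that $(P_n,x_n)\to(P,x)$ if $x_n\to x$, each closed interval of $V_P$ lies in $V_{P_n}$ for large $n$, and the ends converge uniformly there. This defines a second countable topology, which is Hausdorff by (W).

\begin{lemma}\label{lemma: compactness}
If $x_n\in P_n$ and $x_n\to x$, then a subsequence of $(P_n,x_n)$ converges to a pointed wall. Limits of unlinked pairs are unlinked.
\end{lemma}

\begin{proof}
Each $y\in\wt M$ has a neighborhood $N_y$ and an open interval $J\ni\ell(y)$ such that every wall $P$ which meets $N_y$ is defined over $J$, with ends uniformly apart. Indeed, the ends are far apart at a level where $P$ meets $N_y$. They remain so on $V_P\cap J$ by Proposition~\ref{prop: sections}(4), and then $V_P\cap J$ is closed in $J$ because $P$ is closed.

Fix a countable basis of intervals for $L$. By Arzel\`a-Ascoli we may assume that each of them either fails to lie in $V_{P_n}$ for all large $n$, or lies in $V_{P_n}$ for all large $n$ with the ends converging locally uniformly. Consider the levels in intervals of the second kind at which the two limits differ, and let $V$ be the component containing $\ell(x)$. Then $V$ is directed and the limits are descending. By the first paragraph, the union of the limiting geodesics is closed. The last assertion holds because unlinkedness is defined by non-strict inequalities.
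\end{proof}

\subsection{Separating the walls}

\begin{prop}\label{prop: lamination}
There is a minimal essential lamination $\Lambda\subset M$ whose lifted leaves correspond bijectively and equivariantly to a family of walls, such that:
\be
\item The leaf corresponding to $P$ meets exactly the levels $\kappa\in V_P$, each in a line at uniformly bounded distance from $P_\kappa$. The topology of $\wt\Lambda$ is that of pointed walls.
\item A neighborhood of $\Lambda$ is foliated by arcs, called {\em ties}, which are transverse to $\Lambda$ and lie in leaves of $\F$.
\item Each leaf of $\wt\Lambda$ is a properly embedded plane, and meets each small lamination chart in at most one plaque.
\item Either $\Lambda=M$, or $\Lambda$ is transversally a Cantor set.
\ee
\end{prop}

\begin{proof}
The closure of the set of pointed wedges is compact modulo $G$. Inside it, choose a minimal nonempty closed $G$-invariant set $\mathcal P$ which is a union of whole walls. Its walls are pairwise unlinked, so two of their geodesics which meet are equal. By Lemma~\ref{lemma: compactness}, the directions of these geodesics form a continuous line field on a closed subset of $M$. On a neighborhood of this subset, choose a leafwise smooth line field which is tangent to $\F$ and transverse to the geodesics. Its integral curves are the ties.

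Near any point, each wall is a single continuous graph over a disk of ties. Orient the ties there. Of any two such walls, one lies weakly before the other at every common level; we write $P\leq Q$. If $P\leq Q\leq R\leq P$, then the three walls are equal by (W). Hence the walls through a short closed tie form a compact metrizable space $T$ with a closed linear order. There is thus an increasing embedding $f:T\to\R$, and $\mathcal P$ is locally the product of $T$ and a disk.

Choose finitely many such charts modulo $G$, with embeddings $f_i$, and a leafwise smooth partition of unity $\chi_i$ supported well inside them. Move $(P,x)$ along the tie through $x$ by
$$\delta\sum_i\chi_i(x)f_i(P),$$
where each term is signed by the orientation of its own chart. Suppose $(P,x)$ and $(Q,y)$ are close on one tie and $P<Q$. After the move, their signed distance is at least
$$(1-C\delta)\,d(x,y)+\delta\sum_i\chi_i(x)\,|f_i(Q)-f_i(P)|,$$
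where $C$ is independent of $\delta$. This is positive for small $\delta$. We obtain a lamination $\Lambda$ which is minimal and satisfies (1)--(3).

By (3), the leaves of $\Lambda$ are $\pi_1$-injective, none is a sphere or a torus, and there is no end-compressing monogon. The complement is irreducible because $M$ is irreducible and no leaf lies in a ball. Hence $\Lambda$ is essential. A compact leaf would be foliated by its intersection with $\F$ and have Euler characteristic zero, which is impossible. Minimality now gives (4).
\end{proof}

\begin{convention}
From now on a ``wall'' is a leaf $P$ of $\wt\Lambda$. It keeps its domain $V_P$, its ends, and its geodesics $P_\kappa$. For $\kappa\in V_P$, the line $P\cap\kappa$ divides $P$ into the closed half-plane $P^-(\kappa)=\{x\in P\mid \ell(x)\leq\kappa\}$ and the complementary open half-plane $P^+(\kappa)$. A set of walls is {\em open} if its union is open in $\wt\Lambda$.
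\end{convention}

\section{The funnel}\label{section: funnel}

We apply Theorem~\ref{thm: cited} to $\Lambda$. The isotopy can be regarded as a change of the smooth structure of $M$; the smoothness of $\F$ and of the ties is no longer needed. Each wall $P$ becomes a hyperbolic plane, whose ideal circle we denote by $\bdry P$. A nontrivial element of $G$ which preserves $P$ has displacement bounded below, so it has an attracting and a repelling fixed point in $\bdry P$.

\subsection{Funnels and transverse measures}

\begin{defn}
A {\em funnel} is a $G$-equivariant choice of a point $p(P)\in\bdry P$ for each wall $P$, such that the leafwise unit vector field $X_0$ pointing to $p(P)$ is continuous on $\wt\Lambda$. If $g\not=1$ preserves $P$, we say that $P$ is {\em $g$-positive} (resp.\ {\em $g$-negative}) if $p(P)$ is the attracting (resp.\ repelling) fixed point of $g$.
\end{defn}

We write $b$ for a Busemann function on $P$ with gradient $X_0$. The next lemma is the standard invariant measure argument for actions of the affine group; compare Ghys \cite{Gh}.

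\begin{lemma}\label{lemma: measure}
Suppose $\Lambda$ has a funnel.
\be
\item There is a $G$-invariant family of nonatomic measures $\omega_\tau$ of full support on the transversals $\tau$ of $\wt\Lambda$. Their masses are uniformly bounded on short transversals, and
$$\frac{d\omega_{\tau'}}{d\omega_\tau}(P)=e^{b(P\cap\tau')-b(P\cap\tau)}$$
on the walls which meet both $\tau$ and $\tau'$.
\item If $P$ is $g$-negative and $g$ preserves its sides, then $g^{-n}Q\to P$ as $n\to+\infty$, for every wall $Q$ sufficiently close to $P$.
\ee
\end{lemma}

\begin{proof}
(1) The flow of $X_0$ and the flow along the horocycles centered at $p(P)$ define an action of the affine group on the orientation cover of $\Lambda$. This group is amenable, so there is an invariant probability measure, which we push down to $\Lambda$. Its conditional measures on plaques are invariant under both flows, so they are proportional to $e^b\,dA$. We define $\omega_\tau$ by writing the measure locally as $e^{b-b(P\cap\tau)}\,dA\,d\omega_\tau(P)$. The formula and the bound follow, and the support is full by minimality. An atom would grow without bound as $\tau$ moves toward $p(P)$.

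(2) Let $\tau$ meet $P$ and let $a$ be the translation length of $g$ on $P$. For $Q$ close to $P$,
$$\omega_\tau[P,g^{-1}Q]=\omega_{g\tau}[P,Q]\leq e^{-a/2}\omega_\tau[P,Q].$$
On a side from which $P$ is approached, every interval $[P,Q]$ with $Q\not=P$ has positive measure. Iteration gives (2).
\end{proof}

\subsection{Marked rays}\label{subsection: marked rays}

By Theorem~\ref{thm: cited}(3), some $g\not=1$ preserves a wall $P_0$ and both of its sides. If $\mu\in V_{P_0}$ is above both $\kappa$ and $g^{-1}\kappa$ for some $\kappa\in V_{P_0}$, then $\mu$ and $g\mu$ are comparable. Hence there is a path $\alpha$ in $P_0$, from a point $x\in P_0\cap\mu$ to $gx$, along which $\ell$ is weakly monotone.

The wall $P_0$ is approached from at least one side. After replacing $g$ by $g^{-1}$ if necessary, there are arbitrarily short intervals of walls $I=[P_0,Q]$ on that side with $g^{-1}I\subset I$. Let $r_{P_0}$ be the ray $\alpha\cup g\alpha\cup g^2\alpha\cup\cdots$. Since $I\subset g^nI$ for $n\geq0$, every $P\in I$ stays close to $P_0$ along the whole ray. Sliding along ties, we obtain a ray $r_P\subset P$. These rays have two properties.
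\be
\item[(R1)] The path $\rho=\ell\circ r_P$ is weakly monotone and {\em does not depend on $P$}.
\item[(R2)] If $I$ is short enough, the $r_P$ are uniform quasigeodesics, and their endpoints depend continuously on $P$.
\ee
Property (R1) holds because ties lie in levels. For (R2), the periodic ray $r_{P_0}$ is a quasigeodesic. The $r_P$ are then local quasigeodesics with fixed constants on as large a scale as we like, and hence are global ones.

Given a nonempty open set of walls $O\subset I$, we call the $G$-translates of the rays $r_P$, $P\in O$, {\em marked rays}. By minimality, every wall contains one.

\begin{lemma}\label{lemma: dense}
For each wall $P$, the endpoints of the marked rays in $P$ are dense in $\bdry P$.
\end{lemma}

\begin{proof}
Suppose that in each wall all marked rays have the same endpoint. These endpoints form a funnel by (R2). Then $b\to+\infty$ along each $r_P$, $P\in O$. By Lemma~\ref{lemma: measure}(1), the measure of $O$ on the short ties along $r_{P_0}$ tends to infinity, a contradiction.

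Hence some wall has two marked rays with distinct endpoints. By (R2) and minimality, every point $x$ of every wall sees two marked endpoints at a definite visual angle. As $x\to\xi\in\bdry P$, at least one of them approaches $\xi$.
\end{proof}

\subsection{Existence of the funnel}

\begin{thm}\label{thm: funnel}
$\Lambda$ has a funnel, for which one of the following holds:
\be
\item[(A)] For every wall $P$, the closures of the $P^+(\kappa)$ in $P\cup\bdry P$ shrink to $p(P)$ as $\kappa$ increases through $V_P$.
\item[(B)] For every wall $P$ and every $\kappa\in V_P$, the only accumulation point of $P^-(\kappa)$ in $\bdry P$ is $p(P)$.
\ee
\end{thm}

\begin{proof}
For any choice of $O$, Lemma~\ref{lemma: dense} has the following consequence. Given $x\in P$ and $\eta>0$, choose finitely many marked rays in $P$ with sufficiently dense endpoints, and a sufficiently large closed disk $K$ about $x$ which contains their initial points in its interior. Then every connected set which avoids $K$ and the rays has visual diameter less than $\eta$ from $x$. By (R2), the same holds for the corresponding disk and rays of each pointed wall $(P',x')$ near $(P,x)$.

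\s\n
{\bf Case 1.} Suppose that $\rho$ has an upper bound in $V_P$ for some $P$ in the interior of $I$. The same level lies in the domains of all nearby walls, and we let $O$ consist of these.

Given any $(P,x)$ and $\eta$, choose $\kappa\in V_P$ strictly above $K$ and above upper bounds for the finitely many rays. By (R1) and the compactness of $K$, the level $\kappa$ is also above the disk and the rays of every nearby $(P',x')$. Hence the connected set $P'^+(\kappa)$ has visual diameter less than $\eta$.

Taking $P'=P$ and letting $\eta\to0$, we see that the sets $P^+(\kappa)$ shrink to a point $p(P)\in\bdry P$. For nearby $P'$, the set $P'^+(\kappa)$ contains a point close to a fixed point of $P^+(\kappa)$. So the direction of $p(P')$ is within $3\eta$ of that of $p(P)$. This proves continuity, and (A) holds.

\s\n
{\bf Case 2.} Otherwise, let $O$ be the interior of $I$. Every marked ray is then nondecreasing and eventually passes above each level of its wall. It therefore meets $P^-(\kappa)$ in a compact set. The closed half-plane $P^-(\kappa)$ has one end, and a connected neighborhood of this end avoids $K$ and the chosen rays. Since $\eta$ is arbitrary, $P^-(\kappa)$ has a single accumulation point $p(P)$. This point does not depend on $\kappa$, because any two levels have a common upper bound.

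For continuity, we first find $\kappa$ with $P^-(\kappa)\cap K=\varnothing$. Let $\kappa$ range over a maximal totally ordered subset of $V_P$. The compact sets $P^-(\kappa)\cap K$ are nested. They have no common point $y$, since a level just below $\ell(y)$ could be added to the subset. So one of them is empty.

For nearby $(P',x')$ the disk is still on the positive side of this $\kappa$. So are the rays, because they are nondecreasing. Hence $P'^-(\kappa)$ has visual diameter less than $\eta$. Continuity follows as in Case 1, and (B) holds.
\end{proof}

\begin{cor}\label{cor: signs}
Suppose $g\not=1$ preserves $P$.
\be
\item In case (A), for all sufficiently high $\kappa\in V_P$ we have $g\kappa>\kappa$ if $P$ is $g$-positive and $g\kappa<\kappa$ if $P$ is $g$-negative.
\item In case (B), for every $\kappa\in V_P$ comparable to $g\kappa$ we have $g\kappa<\kappa$ if $P$ is $g$-positive and $g\kappa>\kappa$ if $P$ is $g$-negative.
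\ee
\end{cor}

\begin{proof}
As in Section~\ref{subsection: marked rays}, all sufficiently high $\kappa$ are comparable to $g\kappa$. If $g\kappa\geq\kappa$, then $g$ maps $P^+(\kappa)$ into itself, so $P^+(\kappa)$ accumulates at the attracting point of $g$. Similarly $P^-(\kappa)$ accumulates at the repelling point. If $g\kappa\leq\kappa$, the roles of the two points are exchanged. Now apply Theorem~\ref{thm: funnel}.
\end{proof}

\section{Complementary regions}\label{section: complement}

In this section we assume that $\Lambda\not=M$.

\subsection{Solid tori}\label{subsection: solid tori}

The stabilizer of a wall is discrete, fixes an ideal point, and contains no parabolic or elliptic elements. Hence it is trivial or infinite cyclic.

A {\em boundary leaf} is a leaf which is isolated on one side. It is approached from the other side, so it is two-sided and is a plane or an annulus. Fix a smooth line field transverse to $\Lambda$. A {\em gap} is an integral arc which meets $\Lambda$ exactly in its two endpoints. In each chart, only finitely many pairs of adjacent plaques are farther apart than a given distance. Hence, outside a compact subset of the disjoint union of the boundary leaves, each point is an endpoint of a short gap, whose length tends to zero at infinity. Let $\iota$ be the involution which exchanges the endpoints of short gaps.

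No wall $P$ has short gaps everywhere outside a compact subset of $P$. Otherwise these gaps would lead to a single wall $Q$, and each geodesic $P_\kappa$ would be asymptotic to $Q_\kappa$ in both directions. Then $P=Q$ by (W), contradicting Proposition~\ref{prop: lamination}(3). It follows that there are finitely many boundary leaves and that all of them are annuli.

The map $\iota$ permutes the ends of these annuli. It fixes none of them, since it is free and reverses the boundary orientation. For each pair of ends, choose in one of them a circle at a large constant distance from the core geodesic, and in the other its image under $\iota$. We call these the {\em cusp circles}. The gaps on or beyond them are {\em interstitial}. The union $N$ of $\Lambda$ and the interstitial gaps is a compact connected $3$-manifold. Its boundary consists of tori, made of the compact annuli between cusp circles and the annuli of gaps over cusp circles.

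\begin{lemma}\label{lemma: solid tori}
Each component $Z$ of the closure of $M-N$ is a solid torus with $\pi_1(Z)\to G$ injective.
\end{lemma}

\begin{proof}
Each torus of $\bdry N$ is compressible and contains a loop which is essential in $M$, so it bounds a solid torus with essential core. Suppose this solid torus contains $N$. Then a boundary wall $P$ with stabilizer $\langle g\rangle$ lies in a lift which is compact modulo $g$. This is impossible, since $P/\langle g\rangle$ is noncompact and properly embedded in $\wt M/\langle g\rangle$.
\end{proof}

A lift $\wt Z$ therefore meets finitely many walls $P_1,\dots,P_k$, which we call its {\em sides}. They are cyclically ordered, and consecutive sides are joined by arbitrarily short gaps. By Proposition~\ref{prop: lamination}(3) we have $k\geq2$. The sides bound a component $U$ of $\wt M-\wt\Lambda$, which is covered by $\wt Z$ and the adjacent interstitial gaps.

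\subsection{Cuts}

Let $\kappa\leq\mu$, $x\in E_\mu$ and $y\in E_\kappa$. We write $x\leadsto y$ if, for suitable lifts,
$$s_x^+(\kappa)=y\quad\mbox{and}\quad s_{x'}(\kappa)>y\ \mbox{ for all } x'>x.$$
The following properties are consequences of Proposition~\ref{prop: sections}(1) and (2).
\be
\item[(C1)] Given the two levels, each of $x,y$ determines the other. Indeed, $x=\inf\{x'\mid s_{x'}(\kappa)>y\}$.
\item[(C2)] The relation is transitive. If $x\leadsto y$ and $\kappa\leq\kappa'\leq\mu$, then $x\leadsto s_x^+(\kappa')\leadsto y$.
\item[(C3)] If $x\leadsto y$, then $s_x^+=s_y^+$ below $\kappa$.
\ee
A {\em cut} is a section $\sigma$ of $E$ over a connected open set such that $\sigma(\mu)\leadsto\sigma(\kappa)$ whenever $\kappa\leq\mu$.

\begin{lemma}\label{lemma: cuts}
If two cuts agree at one level, then they combine to a cut over the union of their domains.
\end{lemma}

\begin{proof}
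The intersection of the domains is connected. By (C1), the levels at which the cuts agree form an open and closed subset of it, so they agree throughout. Suppose $\kappa\leq\mu$ lie in different domains. By (L1) the interval $[\kappa,\mu]$ lies in the union, so it meets the intersection. We conclude by transitivity.
\end{proof}

\subsection{Coherence}

\begin{thm}\label{thm: coherence}
Let $g\not=1$ preserve every side of $\wt Z$. Then the sides are either all $g$-positive or all $g$-negative.
\end{thm}

\begin{proof}
We refer to $g$-positivity or $g$-negativity as the {\em sign} of a side. Suppose the theorem fails. Since the domains of consecutive sides meet, there are sides $P,P'$ of opposite signs such that $W=V_P\cap V_{P'}$ is nonempty. The set $W$ is directed and $g$-invariant, so it contains a level comparable to its image under $g$. In case (B) this contradicts Corollary~\ref{cor: signs}(2). We therefore assume (A).

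Call one such pair {\em higher} than another if some common level of the first lies above all common levels of the second. This is a strict partial order on a finite set, and we take $(P,P')$ maximal. By Corollary~\ref{cor: signs}(1), $W$ is not cofinal in both $V_P$ and $V_{P'}$. Say it is not cofinal in $V_{P'}$. For $\kappa_0\in W$, the levels $\kappa\geq\kappa_0$ of $W$ then form an interval $[\kappa_0,\lambda)$, where $\lambda\in V_{P'}-V_P$. Since $\lambda$ is the least upper bound of $W$ in $V_{P'}$, it is fixed by $g$.

\s\n
{\em Step 1: A second side meets $\lambda$.}
Otherwise one of the open half-planes of $\lambda$ bounded by $P'\cap\lambda$ lies in $U$. A point of an interstitial gap of $U$ is joined to a side by a short tie. So the points of this half-plane which are far from its boundary lie in $\wt Z$. This is impossible, since $\wt Z/\langle g\rangle$ is compact and $\lambda/\langle g\rangle$ is properly embedded.

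Let $P''$ be such a side. The pair $(P',P'')$ has the common level $\lambda$, which is above $W$. By maximality, {\em $P'$ and $P''$ have the same sign}. The geodesics $P'_\lambda$ and $P''_\lambda$ are $g$-invariant, so both are equal to the axis of $g$ in $\lambda$.

\s\n
{\em Step 2: The sides $P'$ and $P''$ separate below $\lambda$.}
For $\nu<\lambda$ close to $\lambda$, all three walls meet $\nu$. The line $P\cap\nu$ lies between $P'\cap\nu$ and $P''\cap\nu$, because all three walls bound $U$. If $P'_\nu=P''_\nu$, then $P_\nu$ is the same geodesic. This cannot happen for $\nu$ arbitrarily close to $\lambda$, since walls are closed and $\lambda\notin V_P$. Hence $P'_\nu\not=P''_\nu$ for all $\nu<\lambda$ close to $\lambda$.

In particular, $g$ fixes no such $\nu$. After replacing $g$ by $g^{-1}$, which reverses all signs, we may assume that $g\nu>\nu$ and $g^n\nu\to\lambda$. Let $q\in E_\lambda$ be the attracting point of $g$. Let $a'$ and $a''$ be the ends of $P'$ and $P''$ through $q$. We claim that
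\begin{equation}\label{eqn: ends differ}
a'(\nu)\not=a''(\nu).
\end{equation}
Choose $x'_n\in P'_{g^n\nu}$ and $x''_n\in P''_{g^n\nu}$ converging to the same point of the axis. The distance between $g^{-n}x'_n\in P'_\nu$ and $g^{-n}x''_n\in P''_\nu$ tends to zero. For large $n$, each of these sequences advances at each step by nearly the translation length of $g$, away from $a'(\nu)$ and $a''(\nu)$ respectively. Thus the other ends of $P'$ and $P''$ agree at $\nu$, and \eqref{eqn: ends differ} follows.

\s\n
{\em Step 3: $P'$ and $P''$ are $g$-positive.}
Suppose both are $g$-negative. Fix $\nu$ close to $\lambda$. By \eqref{eqn: ends differ}, one of $a'(\nu)$, $a''(\nu)$ differs from $s_q(\nu)$. This step is symmetric in $P'$ and $P''$, and does not depend on the orientation of the circles. So we may assume that $a'=s_q^+$ below $\lambda$ and that $s_q^+(\nu)>s_q(\nu)$.

Let $Q$ be a wall close to $P'$, and let $\sigma_Q$ be its end close to $a'$. By Lemma~\ref{lemma: measure}(2), the geodesics $g^{-n}Q_\lambda$ converge to the axis. Under $g^{-n}$, every point of $E_\lambda-\{q\}$ tends to the repelling point, so $\sigma_Q(\lambda)=q$. Since $\sigma_Q$ is descending, it has only three possible values at $\nu$, and by continuity $\sigma_Q(\nu)=s_q^+(\nu)$. Let $O'$ be an open set of such walls $Q$ which contains $P'$.

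Let $Q\in O'$, let $\mu\geq\lambda$ be in $V_Q$, and put $x=\sigma_Q(\mu)$. We claim that
\begin{equation}\label{eqn: rigid}
\sigma_Q=s_x^+\mbox{ below }\mu,\quad\mbox{and}\quad x\leadsto q.
\end{equation}
Indeed, $\sigma_Q=s_x^\epsilon$ below $\mu$ for some $\epsilon$. Suppose that $\epsilon\not=+$, or that $s_{x'}(\lambda)=q$ for some $x'>x$. Then $\sigma_Q$ is a limit of sections $s_{x'}$ with $s_{x'}(\lambda)\leq q$. This gives $\sigma_Q(\nu)\leq s_q(\nu)$, a contradiction.

By \eqref{eqn: rigid} and (C2), $\sigma_Q$ is a cut over the ray $\{\mu\in V_Q\mid\mu>\lambda\}$. By \eqref{eqn: rigid} and (C1), the ends $\sigma_Q$ of any two walls in $O'$ agree at all their common levels.

By minimality, every wall $Q$ lies in some translate $hO'$, and so acquires a distinguished end $\sigma_Q$. This end does not depend on $h$. Otherwise all walls near $Q$ would share both ends with $Q$, and $Q$ would be isolated by (W). The translates $hO'$ form a $G$-invariant open cover of $\wt\Lambda$, which has a Lebesgue number. Hence any two consecutive sides lie in a common translate.

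Choose consecutive sides $P'=Q_0,Q_1,\dots,Q_n=P''$, with $Q_{i-1},Q_i\in h_iO'$, and let $h_0=1$. Write $R(Q,h)=\{\mu\in V_Q\mid\mu>h\lambda\}$. The distinguished ends are cuts over the rays
$$R(Q_0,h_0),\ R(Q_0,h_1),\ R(Q_1,h_1),\ R(Q_1,h_2),\ \dots,\ R(Q_n,h_n).$$
Successive rays overlap, and the cuts agree on the overlaps. By Lemma~\ref{lemma: cuts} they combine to a single cut. Take $\lambda_1>\lambda$ in $V_{P'}\cap V_{P''}$, and take $\mu\geq\lambda_1$ in the last ray. Then
$$\sigma_{P''}(\mu)\leadsto a'(\lambda_1)\leadsto q.$$
By (C3) and the translate of \eqref{eqn: rigid} by $h_n$, we have $\sigma_{P''}=s_q^+$ below $\lambda$. Thus $\sigma_{P''}=a''$ and $a''(\nu)=a'(\nu)$, contradicting \eqref{eqn: ends differ}.

\s\n
{\em Step 4: $P$ is $g$-positive.}
By Step 2, $g$ moves all sufficiently high levels of $W$ up. If $W$ is cofinal in $V_P$, then $P$ is $g$-positive by Corollary~\ref{cor: signs}(1). If not, Steps 1--3 apply with $P$ and $P'$ exchanged and with the same $g$, and again $P$ is $g$-positive. In both cases $P$ and $P'$ have the same sign, a contradiction.
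\end{proof}

\section{Gluing}\label{section: gluing}

We now construct a leafwise vector field $X$ on $\Lambda$ and a quotient $\Pi:\Lambda\to M'$, on which the orbits of $X$ define a flow $\vp$. If $\Lambda=M$, we take $X=X_0$ and $M'=M$, and pass directly to Section~\ref{subsection: expansivity}.

\subsection{The vector field $X$}

Cover $\Lambda$ by finitely many charts $D_j\times T_j$, where $T_j$ is a Cantor set and the transversals follow the smooth line field of Section~\ref{subsection: solid tori}. Use a partition of unity to write $X_0$ as a sum of fields supported in these charts. Approximate each summand, in the leafwise $C^1$ norm, by a field which is locally constant on $T_j$. Near every point, the sum $X$ is independent of the transverse coordinate. In particular, $\iota$ preserves $X$ along all sufficiently short gaps.

The flow of $X_0$ contracts horocycles at unit rate. If $X$ is close enough to $X_0$, we therefore have:
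\be
\item[(X1)] $db(X)\geq 1/2$.
\item[(X2)] Following the orbits of $X$ backward from $\{b=t\}$ to $\{b=t-a\}$ expands length by at least $e^{a/2}$. In particular, distinct orbits in a wall diverge in backward time.
\ee

Let $P$ be a boundary wall, and let $g$ be the generator of its stabilizer for which $P$ is $g$-positive. By (X2), $g$ acts as an expansion on the line of orbits in $P$, so it preserves exactly one orbit $\gamma_P$. Each of the two closed half-planes bounded by $\gamma_P$ has topological coordinates $(\theta,u)\in\R\times[0,\infty)$ in which the orbits are the lines $\R\times\{u\}$, oriented by $\theta$, and
\begin{equation}\label{eqn: model}
g(\theta,u)=(\theta+1,2u).
\end{equation}

Far from the core geodesic of $P/\langle g\rangle$, the field $X_0$ points almost directly toward the core. We move the cusp circles outward so that they are transverse to $X$, and so that $\iota$ preserves $X$ along all interstitial gaps. A cusp circle then lifts to a graph $\theta=c(u)$ over $u>0$, with $c(2u)=c(u)+1$. The interstitial part of the half-plane is $\{u>0,\ \theta\leq c(u)\}$.

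\subsection{The manifold $M'$}

Let $P_1,\dots,P_k$ be the sides of $\wt Z$. By Theorem~\ref{thm: coherence}, we can identify all the oriented lines $\gamma_{P_i}$ with a single line, equivariantly under $\pi_1(Z)$.

\begin{lemma}\label{lemma: extension}
Let $H\subset P_i$ and $H'\subset P_{i+1}$ be half-planes whose interstitial parts are matched by $\iota$. This matching extends to a homeomorphism $H\to H'$ which preserves oriented orbits, commutes with the common stabilizer of $H$ and $H'$, and restricts to the given identification $\gamma_{P_i}\to\gamma_{P_{i+1}}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm: coherence}, Equation~\eqref{eqn: model} holds in both half-planes for the same $g$. We choose the coordinates so that the given identification preserves $\theta$. On the spaces of orbits, $\iota$ induces a homeomorphism $f$ of $(0,\infty)$ with $f(2u)=2f(u)$. Hence $f$ extends continuously by $f(0)=0$.

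Let $C$ be large. We use $\iota$ where $\theta\leq c(u)$, and we use $(\theta,u)\mapsto(\theta,f(u))$ where $u=0$ or $\theta\geq c(u)+C$. On the remaining segment of each orbit we interpolate affinely in $\theta$.
\end{proof}

We choose these extensions $G$-equivariantly and let $\Pi:\Lambda\to M'$ be the quotient by them. The equivalence relation is closed, because the lengths of the gaps tend to zero at infinity. So $M'$ is compact and metrizable.

\begin{lemma}\label{lemma: manifold}
$M'$ is a closed $3$-manifold, and the images of the orbits of $X$ are the orbits of a continuous flow $\vp$ without fixed points. The corresponding quotient of $\wt\Lambda$ is the universal cover of $M'$, and the resulting isomorphism $\pi_1(M')\cong G$ is induced by a homeomorphism $M'\to M$.
\end{lemma}

\begin{proof}
Near a point of $\Lambda-\bdry N$, take a small chart $D\times T$ in which $X$ is independent of $T$. All its gaps are interstitial, so its quotient is the product of $D$ and an interval. Near a point of $\Lambda\cap\bdry N$ we similarly obtain a half-chart $D\times[0,1)$. Two half-charts are glued by a homeomorphism of their boundary disks which preserves orbits. The only exception is along the lines $\gamma_P$, where $k$ half-charts are glued cyclically along half-disks.

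In each case the result is the product of an interval of an orbit and a transverse disk. The images of the leaves give a foliation of this disk, with a $k$-prong in the exceptional case. Thus $M'$ is a manifold with an oriented $1$-dimensional foliation, which can be parametrized as a flow by Whitney \cite{Wh}.

Collapsing the interstitial gaps maps $N$ onto a compact manifold with torus boundary. The point preimages are points and arcs, so this map induces an isomorphism of fundamental groups by Smale's Vietoris theorem \cite{Sm}. We obtain $M'$ by folding each boundary torus $\bdry Z$ onto a complex $Y$, which is the quotient of $(k\mbox{-prong})\times\R$ by $\pi_1(Z)$. The map $\pi_1(\bdry Z)\to\pi_1(Y)=\pi_1(Z)$ is the one induced by $\bdry Z\subset Z$. By van Kampen's theorem, the natural map $\pi_1(M')\to G$ is an isomorphism. The homeomorphism is given by geometrization and Mostow rigidity.
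\end{proof}

\subsection{Expansivity}\label{subsection: expansivity}

A flow without fixed points is expansive if the following holds (see Bowen-Walters \cite{BW}). For each $\eta>0$ there is $\delta>0$ such that, if $h$ is an increasing homeomorphism of $\R$ with $h(0)=0$ and $d(\vp_t(x),\vp_{h(t)}(y))<\delta$ for all $t$, then $y=\vp_t(x)$ for some $|t|<\eta$.

\begin{prop}\label{prop: expansive}
The flow $\vp$ is expansive.
\end{prop}

\begin{proof}
We work in the universal covers. We first note:
\be
\item[($*$)] If two points of one wall have sufficiently close images under $\Pi$, then they are close in the wall, uniformly over all walls.
\ee
Indeed, take a sequence of counterexamples and translate it to converge to $z,z'$ with $\Pi(z)=\Pi(z')$. If $z=z'$, this contradicts Proposition~\ref{prop: lamination}(3). Otherwise $z$ and $z'$ lie on different sides of one complementary region. A wall near $z$ is equal to or behind the side through $z$, and likewise for $z'$, so no wall passes near both.

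By (X1) and compactness, there is $c>0$ such that $\vp_1$, lifted to any wall, increases $b$ by at least $2c$. Let $x(t)=\vp_t(x)$ and $y(t)=\vp_{h(t)}(y)$ be $\delta$-close for all $t$, with $\delta$ small. Choose walls $P$ and $Q$ whose images contain these orbits.

\s\n
{\em Step 1: The orbits lie in common plaques.}
Let $S$ be the set of non-boundary walls which separate $P$ from $Q$. For each $t$, the points $x(t)$ and $y(t)$ lie in a small chart of $M'$. Their plaques are joined in this chart by the images of at most two short transversals of $\wt\Lambda$, whose union we denote by $\tau_t$. Each wall which crosses the interior of $\tau_t$ does so once. Thus $S$ is exactly the set of non-boundary walls which cross the interior of $\tau_t$.

Suppose $S\not=\varnothing$. There are only countably many boundary walls, so $\omega_{\tau_0}(S)>0$. For $R\in S$, let $z_n=R\cap\tau_n$. Both $\Pi(z_{n+1})$ and $\vp_1(\Pi(z_n))$ are close to $x(n+1)$. By ($*$), we have $b(z_{n+1})\geq b(z_n)+c$ if $\delta$ is small. Lemma~\ref{lemma: measure}(1) gives
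$$\omega_{\tau_n}(S)\geq e^{cn}\,\omega_{\tau_0}(S),$$
which contradicts the bound on the measures of short transversals. Hence $S=\varnothing$. So for every $t$, the points $x(t)$ and $y(t)$ lie in the same plaque, which may be pronged.

\s\n
{\em Step 2: The orbits coincide.}
This is immediate from Step 1 if both are images of lines $\gamma_R$ in boundary walls $R$. Otherwise we may assume that the orbit of $x$ is not. For $t\ll0$, the lift of $x(t)$ to $P$ is then far, within $P$, from $P\cap\bdry\wt N$. Hence the plaque through $x(t)$ lies in $\Pi(P)$, and so does $y(t)$. By ($*$), the two orbits lift to orbits in $P$ which stay close in backward time. They are equal by (X2).

Finally, ($*$) at $t=0$ and (X1) show that $y=\vp_t(x)$ with $|t|$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main thm}]
By Proposition~\ref{prop: expansive} and \cite{IM,Pa}, the flow $\vp$ is pseudo-Anosov. We transport it to $M$ by Lemma~\ref{lemma: manifold}. This proves (1).

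A closed orbit of $\vp$ lifts to the image of an orbit of $X$ in some wall $P$, and there are finitely many choices of $P$ for a given lift. So some positive multiple of the closed orbit is represented by an element $g$ which preserves $P$. By (X1), $P$ is $g$-positive. In case (A), Corollary~\ref{cor: signs} gives a level $\kappa$ with $g\kappa>\kappa$. A transversal from $z\in\kappa$ to $g\kappa$, followed by a path in $g\kappa$ to $gz$, can be tilted to a positive transversal from $z$ to $gz$. In case (B) the same argument applies to $g^{-1}$, and we reverse $\vp$. This proves (2).
\end{proof}

\begin{thebibliography}{Ca4}

\bibitem[BH]{BH} E.\ Bao and K.\ Honda, {\em Definition of cylindrical contact homology in dimension three}, J.\ Topol.\ 11 (2018).

\bibitem[BW]{BW} R.\ Bowen and P.\ Walters, {\em Expansive one-parameter flows}, J.\ Differential Equations 12 (1972).

\bibitem[BR]{BR} E.\ Buckminster and A.\ Rosevear, {\em Foliations forcing closed orbits}, arXiv:2610.10558.

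\bibitem[Ca1]{Ca1} D.\ Calegari, {\em The geometry of $\R$-covered foliations}, Geom.\ Topol.\ 4 (2000).

\bibitem[Ca2]{Ca2} D.\ Calegari, {\em Leafwise smoothing laminations}, Algebr.\ Geom.\ Topol.\ 1 (2001).

\bibitem[Ca3]{Ca3} D.\ Calegari, {\em Foliations with one-sided branching}, Geom.\ Dedicata 96 (2003).

\bibitem[Ca4]{Ca4} D.\ Calegari, {\em Promoting essential laminations}, Invent.\ Math.\ 166 (2006).

\bibitem[CD]{CD} D.\ Calegari and N.\ Dunfield, {\em Laminations and groups of homeomorphisms of the circle}, Invent.\ Math.\ 152 (2003).

\bibitem[Can]{Can} A.\ Candel, {\em Uniformization of surface laminations}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 26 (1993).

\bibitem[CF]{CF} A.\ Chanda and S.\ Fenley, {\em Leafwise quasigeodesic foliations in dimension three and the funnel property}, Ergodic Theory Dynam.\ Systems 43 (2023).

\bibitem[Ch]{Ch} J.\ Christy, {\em Branched surfaces and attractors I: Dynamic branched surfaces}, Trans.\ Amer.\ Math.\ Soc.\ 336 (1993).

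\bibitem[Fe]{Fe} S.\ Fenley, {\em Foliations, topology and geometry of $3$-manifolds: $\R$-covered foliations and transverse pseudo-Anosov flows}, Comment.\ Math.\ Helv.\ 77 (2002).

\bibitem[FP]{FP} S.\ Fenley and R.\ Potrie, {\em Intersection of transverse foliations in $3$-manifolds: Hausdorff leafspace implies leafwise quasi-geodesic}, preprint, 2023.

\bibitem[FL]{FL} S.\ Frankel and M.\ Landry, {\em From quasigeodesic to pseudo-Anosov flows}, preprint, 2025.

\bibitem[Ga]{Ga} D.\ Gabai, {\em Foliations and $3$-manifolds}, Proceedings of the International Congress of Mathematicians (Kyoto, 1990).

\bibitem[GO]{GO} D.\ Gabai and U.\ Oertel, {\em Essential laminations in $3$-manifolds}, Ann.\ of Math.\ 130 (1989).

\bibitem[Gh]{Gh} \'E.\ Ghys, {\em Actions localement libres du groupe affine}, Invent.\ Math.\ 82 (1985).

\bibitem[IM]{IM} T.\ Inaba and S.\ Matsumoto, {\em Nonsingular expansive flows on $3$-manifolds and foliations with circle prong singularities}, Japan.\ J.\ Math.\ 16 (1990).

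\bibitem[Li]{Li} T.\ Li, {\em Commutator subgroups and foliations without holonomy}, Proc.\ Amer.\ Math.\ Soc.\ 130 (2002).

\bibitem[Mo]{Mo} L.\ Mosher, {\em Laminations and flows transverse to finite depth foliations}, preprint, 1996.

\bibitem[Pa]{Pa} M.\ Paternain, {\em Expansive flows and the fundamental group}, Bol.\ Soc.\ Brasil.\ Mat.\ 24 (1993).

\bibitem[Sm]{Sm} S.\ Smale, {\em A Vietoris mapping theorem for homotopy}, Proc.\ Amer.\ Math.\ Soc.\ 8 (1957).

\bibitem[Th]{Th} W.\ Thurston, {\em Three-manifolds, foliations and circles, I}, arXiv:math/9712268.

\bibitem[Wh]{Wh} H.\ Whitney, {\em Regular families of curves}, Ann.\ of Math.\ 34 (1933).

\bibitem[Zu]{Zu} J.\ Zung, {\em Reeb flows transverse to foliations}, Geom.\ Topol.\ 28 (2024).

\end{thebibliography}

\end{document}
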